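\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\NA}{\overline{\mathrm{NA}}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
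\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title[The cone theorem for weighted foliations]{On the cone theorem for weighted foliations on singular K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 32J27, 37F75}
\keywords{Foliations, Adjoint foliated structures, K\"ahler varieties, Cone theorem.}

\begin{document}

\begin{abstract}
We prove the cone theorem for $\sum t_iK_{\cF_i}+B+\bM_X$, where $\sum t_i\cF_i$ is a convex combination of foliations of arbitrary ranks on a normal compact K\"ahler variety with arbitrary singularities. This covers generalized foliated quadruples and adjoint foliated structures in every dimension and rank. We deduce a K\"ahler criterion for adjoint classes.
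\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mori's cone theorem traces the failure of nefness of a canonical class to rational curves of bounded degree. For a foliation $\cF$ on $X$ one wants the same statement for $K_\cF+B+\bM_X$. One also wants it for the classes $tK_\cF+(1-t)K_X+B+\bM_X$ of adjoint foliated structures, and on the singular varieties which a minimal model program produces.

On projective varieties, the rank one case goes back to Bogomolov and McQuillan \cite{BM16} and to Cascini and Spicer \cite{CS25}. Li \cite[Theorem 1.1]{Li26} extended it to generalized foliated quadruples of rank one for which $K_\cF$ is $\Q$-Cartier and $B$ is $\R$-Cartier. In higher rank there are cone theorems for co-rank one foliations on threefolds \cite{Spi20,CS21}, for algebraically integrable foliations \cite{ACSS21,CHLX23}, and for co-rank one foliations with local holomorphic first integrals \cite{CS26}. Adjoint foliated structures have been treated in the algebraically integrable case \cite{CHL24} and in co-rank one on threefolds \cite{Adj26}. On K\"ahler varieties, the case of $\Q$-factorial generalized klt pairs follows from work of Hacon and P\u aun \cite[Theorem 0.5]{HP24} and Ou \cite{Ou25}; see also \cite{CH20,HX26}.

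We treat these settings together. A \emph{weighted foliation} is a formal sum $\bF=\sum_{i=1}^q t_i\cF_i$ of nonzero foliations with real weights $t_i>0$, $\sum t_i=1$. Its canonical class is $K_\bF=\sum t_iK_{\cF_i}$ and its rank is $\sum t_i\rank\cF_i$. Foliations are the case $q=1$, and adjoint foliated structures are the case $\bF=t\cF+(1-t)T_X$.

\begin{theorem}\label{thm:cone}
Let $(X,\bF,B,\bM)$ be a generalized foliated quadruple, where $X$ is a normal compact K\"ahler variety and $\bF=\sum t_i\cF_i$ is a weighted foliation of rank $r$. Put $K=K_\bF+B+\bM_X$. There are at most countably many rational curves $C_j$, $j\in\Lambda$, with
\[
0<-K\cdot C_j\le r+1,
\]
which have the following properties.
\begin{enumerate}
\item If $\NA(X)_{-\infty}$ denotes the closed cone generated by the non-lc centers, then
\[
\NA(X)=\NA(X)_{K\ge0}+\NA(X)_{-\infty}+\sum_{j\in\Lambda}\R_{\ge0}[C_j].
\]
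\item For each K\"ahler class $\omega$, only finitely many $C_j$ satisfy $(K+\omega)\cdot C_j<0$.
\item Given a foliation $\cG$ containing every $\cF_i$, the curves can be chosen so that each is tangent to $\cG$ or contained in $\Sing\cG$. If $\cG$ has rank one, the second case does not occur.
\end{enumerate}
\end{theorem}

The nef part may be transcendental, and only the sum $K$ has to define a class on $X$. For projective $X$ the theorem also holds with $\NE(X)$ (Remark~\ref{rmk:final}). With $q=r=1$ this gives \cite[Theorem 1.1]{Li26} without its two Cartier hypotheses, the cone at infinity being taken closed. For $q=1$ the bound $r+1$ is sharp. It comes from the optimal bend-and-break theorem of Jovinelly, Lehmann and Riedl \cite{JLR25}; a foliated version of that theorem is described in \cite[\S3.1]{LGS26}. When $\rank\cG\ge2$ we assert no tangency for curves inside $\Sing\cG$. We do not construct contractions.

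Here is an outline of the proof. Let $W\ne X$ be a component of the null locus of a nef class $K+\omega$. As in \cite{CH20,HP24}, we enlarge the boundary up to the lc threshold along $W$, and we look for a subadjunction formula in the sense of Kawamata \cite{Kaw98}. We use no resolution of singularities of foliations, and so we cannot assume that a divisor computes the threshold. Instead we construct global polydifferential operators on $X$ by iterating Wronskians along the leaves. The leading symbol of such an operator along $W$ is a nonzero twisted tensor field on $W$. Its existence bounds $-K|_W$ in terms of the slopes of the tangent sheaf of $W$ (Proposition~\ref{prop:subadj}). The algebraicity criterion of Ou \cite{Ou25} and Cao--P\u aun \cite{CP25} then yields rational curves.

Log canonicity enters through Proposition~\ref{prop:operator}, which says that some of these operators have values of very small vanishing order along $W$. They play the part of Frobenius splittings in Schwede's $F$-adjunction \cite{Sch09}. If there were no such operator, the values of all operators would define a filtration, from which we extract a non-lc place. This step adapts Berkovich's proof that spectra are nonempty \cite[Chapter 1]{Ber90} and the approximation of valuations on log smooth models in \cite{JM12}.

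Theorem~\ref{thm:cone} has the following consequence.

\begin{theorem}\label{thm:criterion}
In Theorem~\ref{thm:cone}, suppose that $(X,\bF,B,\bM)$ is log canonical. If $\omega$ is a K\"ahler class with $\omega\cdot C>r+1$ for every rational curve $C$, then $K+\omega$ is K\"ahler. In particular, $K$ is nef if $X$ contains no rational curve.
\end{theorem}

\section{Preliminaries}

A variety is a reduced and irreducible complex space. Throughout, $X$ is a normal compact K\"ahler variety of dimension $n$.

\subsection{Models}
A \emph{model} is a morphism $\pi:Y\to X$ with $Y$ smooth which is a composition of blow-ups over a subset of codimension at least two. By Hironaka's theorems, models dominate all modifications and principalize all coherent ideals. For every K\"ahler class $\omega$ on $X$ there is an effective exceptional $\R$-divisor $Z$ such that $\pi^*\omega-Z$ is K\"ahler. A \emph{divisor over $X$} is a prime divisor on a model, and its \emph{center} is its image in $X$.

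\subsection{Classes and cones}
The K\"ahler classes form an open convex cone in the finite-dimensional space $H^{1,1}_{\rm BC}(X,\R)$, and the nef classes form its closure. The dual cone is $\NA(X)$. Thus a class is K\"ahler if and only if it is positive on $\NA(X)\setminus\{0\}$. Curves of bounded degree with respect to a K\"ahler class have only finitely many classes, by compactness of cycle spaces \cite{Fuj78}.

For a nef class $\alpha$, let $\Null\alpha$ be the union of the positive-dimensional subvarieties $Z$ with $\alpha^{\dim Z}\cdot Z=0$.

\begin{theorem}[{\cite[Corollary 4.20, Theorem 4.21]{HP24}, \cite[Section 2]{DHP24}}]\label{thm:null}
Let $\alpha$ be nef and $\omega$ K\"ahler. Then $\Null\alpha$ is analytic, and it is empty only if $\alpha$ is K\"ahler. If $\alpha^n>0$, there are $\kappa>0$, a model $\pi:Y\to X$, a nef class $N$ and an $\R$-divisor $D\ge0$ on $Y$ such that
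\[
\pi^*(\alpha-\kappa\omega)=N+D,\qquad \pi(\Supp D)=\Null\alpha .
\]
\end{theorem}

This is the singular version of \cite{CT15}. The decomposition is obtained by pulling back a K\"ahler current in $\alpha$ with weak analytic singularities exactly along $\Null\alpha$. Every component $W$ of $\Null\alpha$ satisfies $\alpha^{\dim W}\cdot W=0$. Otherwise $\alpha$ would be big on a resolution of $W$, and no null subvariety would pass through a general point of $W$.

\subsection{Foliations}
A \emph{foliation} $\cF$ of rank $s$ is a saturated subsheaf $T_\cF\subset T_X$ of rank $s$ which is closed under Lie brackets. We write $K_\cF$ additively for the reflexive sheaf $(\det T_\cF)^*$. Restriction to the leaves maps $s$-forms to sections of $K_\cF$.

We call $\cF$ \emph{regular} at $x$ if some form $dy_1\wedge\dots\wedge dy_s$ generates $K_\cF$ at $x$. The dual vector fields are then holomorphic and commute. Their flows identify $X$ near $x$ with a product $\Delta^s\times X'$ whose leaves are the polydiscs $\Delta^s\times\{x'\}$. The remaining points form an analytic set $\Sing\cF$ of codimension at least two. A curve is \emph{tangent} to $\cF$ if it is not contained in $\Sing\cF$ and generically lies in a leaf.

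Let $E$ be a prime divisor on a model $Y$. At a general point of $E$ there are coordinates in which the induced foliation $\cF_Y$ is spanned by $\partial_{z_1},\dots,\partial_{z_s}$, and either $E=\{z_1=0\}$, or $s<n$ and $E=\{z_n=0\}$. We put $\epsilon_\cF(E)=1$ in the first case and $\epsilon_\cF(E)=0$ in the second. For a reduced snc divisor $\Sigma$ on $Y$ set
\[
K^{\log}_{\cF,Y}=K_{\cF_Y}+\sum_{E\subset\Sigma}\epsilon_\cF(E)E .
\]
These coordinates show that restriction to the leaves is a morphism $\Omega^s_Y(\log\Sigma)\to K^{\log}_{\cF,Y}$ which is surjective in codimension one.

\subsection{Generalized foliated quadruples}
Let $\bF=\sum_{i=1}^q t_i\cF_i$ be a weighted foliation, $r_i=\rank\cF_i$ and $r=\sum t_ir_i$. A \emph{generalized foliated quadruple} (\emph{gfq}) $(X,\bF,B,\bM)$ is given by a model $\pi:Y\to X$, a nef class $\bM_Y\in H^{1,1}(Y,\R)$ and an $\R$-divisor $B_Y$ with $B=\pi_*B_Y\ge0$, such that
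\[
\textstyle\sum t_iK_{\cF_{i,Y}}+B_Y+\bM_Y=\pi^*K\quad\text{for some }K\in H^{1,1}_{\rm BC}(X,\R).
\]
We write $K=K_\bF+B+\bM_X$. On higher models we pull back both $\bM_Y$ and $\sum t_iK_{\cF_{i,Y}}+B_Y$. The \emph{log discrepancy} of a divisor $E$ over $X$ is
\[
A(E)=\textstyle\sum t_i\epsilon_{\cF_i}(E)-\operatorname{mult}_EB_Y .
\]
A \emph{non-lc center} is the center of a divisor with $A(E)<0$, and the gfq is \emph{log canonical} if there is none. The cone $\NA(X)_{-\infty}$ is the closed convex cone generated by the images of $\NA(Z)$, where $Z$ runs over the normalizations of the non-lc centers.

A \emph{log model} is a model $Y$ on which $\bM_Y$ is defined, together with a reduced snc divisor $\Sigma$ containing $\Supp B_Y$ and the exceptional locus. With $A_Y=\sum_{E\subset\Sigma}A(E)E$ we have
\begin{equation}\label{eq:crepant}
\textstyle\sum t_iK^{\log}_{\cF_i,Y}-A_Y+\bM_Y=\pi^*K .
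\end{equation}
A log model $(Y',\Sigma')$ is \emph{higher} if $Y'$ dominates $Y$ and $\Sigma'$ contains the preimage of $\Sigma$.

\begin{definition}
A positive-dimensional subvariety $W\ne X$ with ideal $I$ is a \emph{limit lc center} if no non-lc center contains $W$ and $\inf_E A(E)/\ord_E(I)=0$, where $E$ runs over the divisors with center $W$.
\end{definition}

\subsection{Slopes}\label{ss:slopes}
Let $W\subset X$ be a subvariety of dimension $d\ge1$ and let $\nu:V\to W$ be a projective resolution. Given a K\"ahler class $\chi$ on $X$, we compute degrees and slopes on $V$ with the movable class $\gamma=\nu^*\chi^{d-1}$. They are unaffected by changes over a subset of codimension two in $W$. We use Harder--Narasimhan filtrations and the additivity of $\mu_{\min}$ on tensor products modulo torsion; see \cite{GKP16} and \cite[Section 4]{Ou25}. For a coherent sheaf $\cS$ on $X$ or $W$ we put $\mu_{\min}(\cS)=\mu_{\min}(\nu^*\cS/\text{torsion})$.

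If $\cE\subset T_V$ has Harder--Narasimhan slopes $\mu_1\ge\mu_2\ge\cdots$, repeated according to rank, we set
\[
\varphi_\cE(x)=\max\Big\{\sum k_b\mu_b \;:\; 0\le k_b\le1,\ \sum k_b\le x\Big\}\qquad(x\ge0).
\]
This function is concave, and $\deg\cS\le\varphi_\cE(\rank\cS)$ for every $\cS\subset\cE$.

\section{Wronskian operators}

Let $\cF$ be a foliation of rank $s$. For $j\ge0$ put $N_j=\binom{j+s}{s}$ and $w_j=jN_j/(s+1)$. In leaf coordinates $z_1,\dots,z_s$, the generalized Wronskian of $N_j$ functions is
\[
\Wr_{\cF,j}(f_1,\dots,f_{N_j})=\det\big(\partial^\beta f_a/\beta!\big)_{|\beta|\le j,\ 1\le a\le N_j}\,(dz_1\wedge\dots\wedge dz_s)^{w_j}.
\]
It is the exterior product of the leafwise $j$-jets of the $f_a$. Hence it is a section of $w_jK_\cF$ which does not depend on the coordinates, and multiplying all the $f_a$ by a function $u$ multiplies it by $u^{N_j}$. We call $w_j$ its \emph{degree}. Evaluating on the monomials of degree $j$ in $f_0,\dots,f_s$ gives
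\begin{equation}\label{eq:monomial}
\Wr_{\cF,j}\big((f^\beta)_{|\beta|=j}\big)=\pm\Wr_{\cF,1}(f_0,\dots,f_s)^{w_j}.
\end{equation}
Indeed, this is a polynomial identity in the jets. So we may assume that $f_0=1$ and that $f_1,\dots,f_s$ are the leaf coordinates, and then the matrix is unitriangular.

For the rest of this section fix a gfq, a log model $\pi:(Y,\Sigma)\to X$ and a component $E$ of $\Sigma$. Put $\cF_0=T_X$, $r_0=n$ and $\ft=\cO_X(-K_X)$. Sums over $i$ run from $1$ to $q$.

\begin{definition}\label{def:approx}
A \emph{$\delta$-approximation} consists of rational numbers $0<t_i'\le t_i$, a $\Q$-divisor $A'$ with
\[
\textstyle\big(\sum(t_i-t_i')\big)\Sigma\le A_Y-A'\le\delta\Sigma,
\]
and an integer $m>0$ such that $mA'$ and $m_i=mt_i'$ are integral and the line bundle $\cL=mA'-\sum m_iK^{\log}_{\cF_i,Y}$ is $\pi$-generated. We put $\fb=\pi_*\cL$.
\end{definition}

As $B\ge0$, a non-exceptional component $S$ of $\Sigma$ has coefficient at most $\sum t'_i\epsilon_{\cF_i}(S)$ in $A'$. So sections of $\fb$ are holomorphic sections of $-\sum m_iK_{\cF_i}$ outside a subset of codimension two in $X$.

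\begin{definition}
Fix a $\delta$-approximation. Take a product of Wronskians along $\cF_0,\dots,\cF_q$ in disjoint sets of arguments. Suppose that its total degree is $l_0$ along $\cF_0$ and $lm_i$ along $\cF_i$ for all $i\ge1$, where $l,l_0\ge0$ are integers. Multiply it by two further arguments $b\in\fb^{\otimes l}$ and $\tau\in\ft^{\otimes l_0}$, omitting $b$ if $l=0$ and $\tau$ if $l_0=0$. By normality the result is a holomorphic function. We call this an \emph{elementary operator} of weights $w=lm$ and $w'=l_0$.

A \emph{Wronskian operator} is obtained from elementary operators by repeatedly substituting operators, in new variables, for function arguments. Its weights $w,w'$ are the sums of the weights of its constituents, and $M$ denotes the number of its arguments.
\end{definition}

Since $\Wr_{\cF,0}(f)=f$, the identity and the product of two functions are elementary operators. A Wronskian operator is a $\C$-multilinear morphism of sheaves on the whole of $X$,
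\[
P:\cS_1\times\dots\times\cS_M\to\cO_X,\qquad \textstyle\bigotimes_a\cS_a=\fb^{\otimes w/m}\otimes\ft^{\otimes w'} .
\]
For a function $y$ put $(\ad_{a,y}P)(s_1,\dots,s_M)=P(\dots,ys_a,\dots)-yP(s_1,\dots,s_M)$. The operations $\ad_{a,y}$ commute. We say that $P$ has \emph{order at most $k$} in a set of functions $\cY$ if it is killed by every product of more than $k$ operations $\ad_{a,y}$ with $y\in\cY$.

\begin{lemma}\label{lem:order}
There is a constant $c_E\ge0$, independent of the approximation, such that every Wronskian operator $P$ has the following properties.
\begin{enumerate}
\item On any open set, $P$ has order at most $rw+nw'$ in the set of all functions, at most $w+w'$ in any single function, and at most $nw'$ in the set of common first integrals of $\cF_1,\dots,\cF_q$.
\item If $s_a$ are local sections of $\cS_a$ and $g_a$ are functions on $Y$ near a general point of $E$, with poles allowed along $E$, then
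\[
\ord_EP(g_1s_1,\dots,g_Ms_M)\ge\textstyle\sum_a\ord_Eg_a-wA(E)-c_Ew'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the Leibniz rule, bounds for the order add under products and substitution. A Wronskian of degree $w_j$ along $\cF_i$ is linear over the first integrals of $\cF_i$. Each term of its determinant involves $\partial_{z_1}$ exactly $w_j$ times and has $r_iw_j$ derivatives in all. On a dense open set, a given function is locally a first integral or can be taken as $z_1$. Since $\sum m_i\le m$ and $\sum r_im_i\le rm$, this proves (1).

It suffices to prove (2) for elementary operators. For each foliation use coordinates as in the definition of $\epsilon_{\cF_i}(E)$, replacing $z_1$ by $\log z_1$ if $\epsilon_{\cF_i}(E)=1$. The coordinate vector fields along the leaves then do not decrease $\ord_E$, and the coordinate volume form generates $K^{\log}_{\cF_i,Y}$. With respect to these generators, a section of $\fb$ has order at least $-m\operatorname{mult}_EA'\ge-mA(E)$, and the sections of $\ft$ have poles of bounded order.
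\end{proof}

Let $p(P)\ge0$ be the least order along $E$ of a value of $P$ on local sections.

\begin{proposition}\label{prop:operator}
Assume that no non-lc center contains $W=\pi(E)$. For every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-approximation admits a Wronskian operator $P$ with
\[
p(P)+w'+M<\varepsilon w .
\]
\end{proposition}

\begin{proof}
Take a general point of $E$, with image $x\in W$. Let $R$ be the localization of $\cO_{X,x}$ at the ideal of $W$. The germ of $E$ defines a valuation $\ord_E$ which is nonnegative on $R$. Choose a nonzero $h\in\cO_{X,x}$ vanishing on $\pi(\Sigma)$. After replacing $h$ by a power, it lies in the fractional ideal $\ft\cdot\cO_Y(K_Y+\Sigma)$ near $\pi^{-1}(x)$. Put $c=\ord_Eh$ and $\delta=\varepsilon/(2+4c)$.

Define the \emph{level} of $P$ to be $\varepsilon w-w'-M$. Suppose that for some $\delta$-approximation the level of every $P$ is at most $p(P)$. We will find a non-lc center containing $W$.

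\smallskip
\emph{Step 1: a filtration.} Call $v:R\to[0,\infty]$ \emph{admissible} if $v(0)=\infty$, $v(1)=0$,
\[
v(f+g)\ge\min\{v(f),v(g)\},\qquad v(fg)\ge v(f)+v(g),\qquad v(f^l)=lv(f)\quad(l\ge1),
\]
and if for all $b\in\fb_x$, $\tau\in\ft_x$ and $f_{ia},f_a\in R$ we have
\begin{align}
v\Big(b\prod_i\Wr_{\cF_i,1}(f_{i0},\dots,f_{ir_i})^{m_i}\Big)&\ge\varepsilon m+\sum_{i,a}m_iv(f_{ia}),\label{eq:adm1}\\
v\big(\tau\Wr_{\cF_0,1}(f_0,\dots,f_n)\big)&\ge-1+\sum_av(f_a).\label{eq:adm2}
\end{align}
Wronskian operators accept function arguments in $R$, and their values then lie in $R$. For $f\in R$ let $\Phi(f)$ be the supremum of the numbers $\lambda$ such that $f$ is a finite sum of values of operators of level at least $\lambda$. The identity operator and our assumption give $-1\le\Phi\le\ord_E$. Moreover $\Phi(f+g)\ge\min\{\Phi(f),\Phi(g)\}$ and $\Phi(fg)\ge\Phi(f)+\Phi(g)$. We claim that
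\[
v_0(f)=\lim_l\Phi(f^l)/l=\sup_l\Phi(f^l)/l
\]
is admissible. For any real $\lambda<v_0(f)$ there is a constant $C$ with
\begin{equation}\label{eq:fekete}
\Phi(f^a)\ge a\lambda-C\quad\text{for all }a\ge0 .
\end{equation}
With the binomial formula, this gives all the conditions except \eqref{eq:adm1} and \eqref{eq:adm2}.

To prove \eqref{eq:adm1}, let $g$ be the element on its left side and take $\lambda_{ia}<v_0(f_{ia})$. Given $j\ge1$, let $w_{ij}$ be the degree of $\Wr_{\cF_i,j}$ and put $l=\prod_iw_{ij}\ge j$. Consider the elementary operator made of $lm_i/w_{ij}$ copies of $\Wr_{\cF_i,j}$ for each $i\ge1$. Evaluate it on $b^{\otimes l}$ and, in each copy of $\Wr_{\cF_i,j}$, on the monomials of degree $j$ in $f_{i0},\dots,f_{ir_i}$. By \eqref{eq:monomial} the value is $\pm g^l$. Each $f_{ia}$ occurs with total exponent $lm_i$, while there are only $\sum_i lm_i(r_i+1)/j$ monomials. Hence multilinearity and \eqref{eq:fekete} give
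\[
\Phi(g^l)\ge l\Big(\varepsilon m+\sum_{i,a}m_i\lambda_{ia}\Big)-O(l/j).
\]
Divide by $l$, and let $j\to\infty$ and then $\lambda_{ia}\to v_0(f_{ia})$. This proves \eqref{eq:adm1}. The same argument with one copy of $\Wr_{\cF_0,j}$ proves \eqref{eq:adm2}. Note that $v_0(h)\le c$.

\smallskip
\emph{Step 2: a valuation.} If $v$ is admissible and $v(u)<\infty$, the sequence $v(u^lf)-lv(u)$ is nondecreasing in $l$. Let $v_u(f)$ be its limit. Then $v_u\ge v$ and $v_u(uf)=v_u(f)+v(u)$. The function $v_u$ is admissible: for \eqref{eq:adm1} and \eqref{eq:adm2}, multiply all the function arguments by $u^l$ and use the homogeneity of Wronskians.

Consider the admissible $v$ such that $v(hf)=v(f)+v_0(h)$ for all $f$. This set contains $(v_0)_h$, and it is stable under suprema of chains and under $v\mapsto v_u$. By Zorn's lemma it has a maximal element $v$. Then $v_u=v$ whenever $v(u)<\infty$, so $v(uf)=v(u)+v(f)$ for all $u,f$.

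The prime ideal $\mathfrak p=\{v=\infty\}$ is zero. Otherwise it defines a proper irreducible germ in $(X,x)$, which meets the smooth locus because $h\notin\mathfrak p$. Looking at a general point of this germ, we find $f_1\in\mathfrak p$, $f_2,\dots,f_n\in R$ and $\tau\in\ft_x$ with $\tau\Wr_{\cF_0,1}(1,f_1,\dots,f_n)\notin\mathfrak p$. This contradicts \eqref{eq:adm2}. Hence $v$ extends to a real valuation of $\Frac R$, with $v(h)\le c$.

\smallskip
\emph{Step 3: a divisor.} By relative GAGA, models and coherent sheaves on them are algebraic over $\cO_{X,x}$. So $v$ has a center on each model, and $v(\fj)$ is defined for every coherent fractional ideal $\fj$. For a divisor $D$ put $v(D)=v(\cO(-D))$, extended $\R$-linearly. These numbers are unchanged by pullback, and $v(\Sigma)\le v(h)\le c$.

Let $(Y',\Sigma')$ be a higher log model; we omit pullbacks from the notation. For $0\le i\le q$ define a divisor $U_i'$ on $Y'$ by $K^{\log}_{\cF_i,Y'}=K^{\log}_{\cF_i,Y}+U_i'$. Then
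\[
A_{Y'}=A_Y+\textstyle\sum t_iU_i'.
\]
Write the image of $\Omega^{r_i}_{Y'}(\log\Sigma')$ as $\fj_i'\cdot K^{\log}_{\cF_i,Y}$. Thus $\fj_i'\subset\cO(U_i')$, with equality in codimension one. If $(Y'',\Sigma'')$ is higher still, the determinant of $\Omega_{Y'}(\log\Sigma')\to\Omega_{Y''}(\log\Sigma'')$ has divisor $U_0''-U_0'$. Cramer's rule gives
\begin{equation}\label{eq:cramer}
\fj_i''\subset\fj_i'\cdot\cO(U_0''-U_0'),\qquad\text{and likewise}\qquad\fj_i'\subset\cO(U_0').
\end{equation}

At the center of $v$, the sheaf $\Omega_{Y'}(\log\Sigma')$ is generated by forms $d\log f$ with $f\in\Frac R$, and $\cL$ is generated by an element of $\fb_x$. Along a foliation of rank $s$,
\[
d\log(f_1/f_0)\wedge\dots\wedge d\log(f_s/f_0)=\Wr_{\cF,1}(f_0,\dots,f_s)/(f_0\cdots f_s).
\]
Therefore \eqref{eq:adm2}, the choice of $h$, and \eqref{eq:adm1} imply
\[
v(U_0')\le1+c,\qquad \textstyle\sum t_i'v(\fj_i')-v(A')\ge\varepsilon .
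\]
By \eqref{eq:cramer} we have $v(\fj'_i)\ge-1-c$. So Definition~\ref{def:approx} gives
\[
\textstyle\sum t_iv(\fj_i')-v(A_Y)\ge\varepsilon-\delta(1+c)-\delta c=\varepsilon/2 .
\]
Since $v(U_0')$ is bounded above, we can choose $Y'$ so that $v(U_0''-U_0')<\varepsilon/2$ for every higher $Y''$. Choose $Y''$ with $\fj_i'\cO_{Y''}=\cO(-J_i)$ for all $i$. Then $U_i''\le-J_i+U_0''-U_0'$ by \eqref{eq:cramer}, and
\[
v(A_{Y''})\le v(A_Y)-\textstyle\sum t_iv(\fj_i')+v(U_0''-U_0')<0 .
\]
So some component $E'$ of $\Sigma''$ has $A(E')<0$ and $v(E')>0$. A germ at $x$ which vanishes on the center of $E'$ has positive value, so it is not a unit of $R$. Hence this center contains $W$, a contradiction.
\end{proof}

\section{Slope estimates}

We keep the notation $\nu:V\to W$, $\chi$, $\gamma$ of \S\ref{ss:slopes}, and $I$ is the ideal of $W$. The first two lemmas control the source and the target of a Wronskian operator.

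\begin{lemma}\label{lem:direct}
Let $g:Z\to V$ be a surjective projective morphism from a compact K\"ahler manifold, and let $\cH$ be a line bundle on $Z$.
\begin{enumerate}
\item If $\xi\in H^{1,1}(V,\R)$ and $c_1(\cH)+g^*\xi$ contains a smooth semipositive form, then $\mu_{\min}(g_*(K_Z\otimes\cH))\ge(K_V-\xi)\cdot\gamma$.
\item There is a constant $C$ with $\mu_{\max}(g_*\cH^{\otimes p})\le Cp$ for all $p\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Represent $\xi$ by a smooth form and give $\cH$ a metric with curvature $\ge-g^*\xi$. Locally on $V$ we can twist it by a potential of $\xi$ to make it semipositive. By \cite{PT18} and \cite[Theorem 21.1]{HPS18}, the $L^2$ metric on $g_*(K_{Z/V}\otimes\cH)$ is then a semipositive singular metric, and so are the induced metrics on determinants of torsion-free quotients $\mathcal Q$. Thus $c_1(\mathcal Q)+(\rank\mathcal Q)\xi$ is pseudo-effective.

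(2) Take a K\"ahler class $\omega$ on $Z$ with $\omega-c_1(\cH)$ K\"ahler. Put $k=\dim Z-d$ and $e=g_*\omega^k\in\R_{>0}$. Let $\cS\subset g_*\cH^{\otimes p}$ have rank $\rho$. For a local frame $s_a$ of $\cS$, the determinant $\det(s_a(z_b))$ is not identically zero on some component of the $\rho$-fold fibre product of $Z$ over $V$ which dominates $V$. Let $Z'$ be a K\"ahler resolution of this component, and denote pullback from the $b$-th factor by an index $b$. We obtain a meromorphic section of $p\sum_b\cH_b-\det\cS$ whose poles lie over a subset of codimension two in $V$. Intersect its divisor with $\Theta=\gamma\cdot\prod_b\omega_b^k$. If $e'>0$ is the integral of $\prod_b\omega_b^k$ over a general fibre of $Z'\to V$, we get
\[
e'\deg\cS\le p\sum_b\omega_b\cdot\Theta=p\rho\,\frac{e'}{e}\,(\omega^{k+1}\cdot g^*\gamma).
\]
The equality holds because the $b$-th projection pushes $\prod_{a\ne b}\omega_a^k$ forward to the constant $e'/e$.
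\end{proof}

\begin{lemma}\label{lem:source}
Let $(Y,\Sigma)$ be a log model of a gfq such that $I\cO_Y=\cO_Y(-G)$ with $\Supp G\subset\Sigma$. For all $\delta,\varepsilon>0$ there is a $\delta$-approximation with $\mu_{\min}(\fb)\ge-m(K\cdot\gamma+\varepsilon)$.
\end{lemma}

\begin{proof}
Take $\eta>0$ with $\eta\chi\cdot\gamma<\varepsilon$ and put $\xi=K+\eta\chi$. By \eqref{eq:crepant},
\[
\textstyle A'-\sum t_i'K^{\log}_{\cF_i,Y}+\pi^*\xi=\bM_Y+\big(\eta\pi^*\chi-(A_Y-A')\big)+\sum(t_i-t_i')K^{\log}_{\cF_i,Y}.
\]
Choose a $\Q$-divisor $A'$ on $\Sigma$ such that all coefficients of $A_Y-A'$ lie in $(0,\delta]$ and the middle term is K\"ahler. For $t_i'$ close enough to $t_i$, the inequalities of Definition~\ref{def:approx} hold and the whole class is K\"ahler. So $\cL$ is $\pi$-very ample for large and divisible $m$.

For such $m$, relative Serre vanishing gives $I\fb=\pi_*\cL(-G)$. It also shows that $\fb/I\fb$ has a filtration with quotients $\pi_*(\cL(-G')|_S)$, where $S$ is a component of $G$ and $0\le G'\le G$. If $\pi(S)\ne W$, the quotient is torsion. Otherwise take a smooth projective modification $S'\to S$ with a morphism $g:S'\to V$, and let $\cH$ be the pullback of $\cL(-G')|_S\otimes K_S^{-1}$. The quotient is $\nu_*\cS$, where $\cS=g_*(K_{S'}\otimes\cH)$. The map $\nu^*\nu_*\cS\to\cS$ is generically bijective, and it is surjective where $\nu$ is finite. So $\nu_*\cS$ and $\cS$ have the same slopes. For large $m$ the class $c_1(\cH)+m\xi$ is the pullback of a K\"ahler class on $S$. Lemma~\ref{lem:direct}(1) now gives $\mu_{\min}(\fb)\ge(K_V-m\xi)\cdot\gamma$, which suffices for large $m$.
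\end{proof}

Let $\cG$ be a foliation containing every $\cF_i$. We define a saturated subsheaf $\cE_W\subset T_V$ as follows. If $W\not\subset\Sing\cG$, it is the annihilator of the image in $\Omega_V$ of $\ker(\Omega_X\to T_\cG^*)$. In a chart $\Delta^s\times X'$ it is generically the relative tangent sheaf of $W\to X'$. If $W\subset\Sing\cG$, we put $\cE_W=T_V$ when $\rank\cG\ge2$ and $\cE_W=0$ when $\rank\cG=1$. In each case $\cE_W$ is closed under Lie brackets.

\begin{lemma}\label{lem:integrals}
Let $W$ be a limit lc center. There are $c_0\in(0,1]$, an open set $U\subset X$ meeting $W$, and a set $\cY\subset\cO(U)$ with the following properties.
\begin{enumerate}
\item The forms $dy$, $y\in\cY$, span the annihilator of $\cE_W$ at general points of $W\cap U$.
\item Let $E$ be a divisor with center $W$. Near a general point of $E$ over $U$, each $y\in\cY$ is a sum $y_0+y_1$, where $y_0$ is a holomorphic first integral of $\cG$ and $\ord_Ey_1\ge c_0\ord_E(I)$.
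\end{enumerate}
\end{lemma}

\begin{proof}
If $W\not\subset\Sing\cG$, take the functions pulled back from $X'$. If $\cE_W=T_V$, take $\cY=\emptyset$. It remains to treat the case where $\cG$ has rank one and $W\subset\Sing\cG$. Then $\cF_i=\cG$ for all $i$.

On a high enough log model $Y$, the ideal $I\cO_Y$ is $\cO_Y(-G)$, and the image of $\pi^*\Omega_X\to K_{\cG_Y}$ is a line bundle $K_{\cG_Y}-J$ with $J\ge0$. The divisor $\Theta=J+B_Y$ is compatible with pullback to higher models. Over $X$, the class of $-\Theta$ is the sum of the nef classes $K_{\cG_Y}-J$ and $\bM_Y$, and $\pi_*\Theta\ge0$. By the negativity lemma \cite[Lemma 3.39]{KM98}, applied locally on $X$, we have $\Theta\ge0$, and $\Supp\Theta$ is a union of fibres of $\pi$.

Suppose that the fibre over some $x\in W$ misses $\Supp\Theta$. Then $K_{\cG_Y}-J$ is numerically trivial on this connected fibre. It is generated by differentials of functions on $X$, so a single $dy$ generates it along the whole fibre. Near $x$ we have $\pi_*J\le\pi_*\Theta=0$. Hence $dy$ generates $K_\cG$ at $x$, contrary to $x\in\Sing\cG$.

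Thus $\Theta\ge c_0G$ for some $c_0\in(0,1]$. Let $E$ have center $W$, and let $\partial$ generate $-K^{\log}_{\cG,Y}$ at a general point of $E$. For any function $y$ on $X$,
\[
\ord_E(\partial y)\ge\operatorname{mult}_EJ+\epsilon_\cG(E)=\operatorname{mult}_E\Theta+A(E)\ge c_0\ord_E(I).
\]
In suitable coordinates $\partial$ is $\partial_{z_1}$ or $z_1\partial_{z_1}$, so $y_0=y|_{z_1=0}$ has the required property. We may therefore take $\cY=\cO(U)$ for a small Stein open set $U$.
\end{proof}

The next proposition is our form of subadjunction.

\begin{proposition}\label{prop:subadj}
If $W=X$, or if $W$ is a limit lc center, then $-K\cdot\gamma\le\varphi_{\cE_W}(r)$.
\end{proposition}

\begin{proof}
Write $\cE=\cE_W$. If $W=X$, we compute on a log model, where $B_Y\cdot\gamma\ge0$ and $\bM_Y\cdot\gamma\ge0$. This gives $-K\cdot\gamma\le\sum t_i\deg T_{\cF_i}\le\sum t_i\varphi_\cE(r_i)\le\varphi_\cE(r)$.

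Let $W$ be a limit lc center. Fix $\eta>0$ and a divisor $E$ with center $W$ such that $A(E)\le\eta e$, where $e=\ord_E(I)$. Fix a log model as in Lemma~\ref{lem:source} which contains $E$. For any $\varepsilon>0$, Proposition~\ref{prop:operator} and Lemma~\ref{lem:source} provide an approximation and an operator $P$ such that, with $p=p(P)$,
\begin{equation}\label{eq:small}
p+w'+M<\varepsilon w,\qquad\mu_{\min}(\fb)\ge-m(K\cdot\gamma+\varepsilon).
\end{equation}
Below, $\theta$ stands for varying quantities of the form $C\eta+C'\varepsilon$. Here $C$ does not depend on $\eta$, $E$ or $\varepsilon$, and $C'$ does not depend on $\varepsilon$.

\smallskip
\emph{Step 1: the leading term.} Taking the leading coefficient along $E$ gives a nonzero operator
\[
\bar P:\cS_1\times\dots\times\cS_M\to\cN=\pi_*\cO_E(-pE),
\]
whose target is a torsion-free $\cO_W$-module. We claim that
\begin{equation}\label{eq:lowerorder}
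\bar P\text{ has order at most }\theta w\text{ in }I,\text{ and order at most }\theta w\text{ in }\cY .
\end{equation}
Apply $k$ operations $\ad_{a,y}$ with $y\in\cY$ to $P$. Near a general point of $E$, expand them using $y=y_0+y_1$. By Lemma~\ref{lem:order}(1), the terms with more than $nw'$ factors $\ad_{a,y_0}$ vanish. By Lemma~\ref{lem:order}(2), the values of the other terms have order at least
\[
(k-nw')c_0e-wA(E)-c_Ew'
\]
along $E$. If these operations do not kill $\bar P$, this number is at most $p$, and so $k\le\theta w$ by \eqref{eq:small}. For local sections $y$ of $I$ the same argument applies with $y_0=0$.

\smallskip
\emph{Step 2: the symbol.} Let $j$ be maximal such that some operator
\[
P_u=\ad_{a_1,u_1}\cdots\ad_{a_j,u_j}\bar P,\qquad u_1,\dots,u_j\text{ local sections of }I,
\]
is nonzero, and fix such $a_1,\dots,a_j$. Let $k$ be maximal such that, for some indices $a'_1,\dots,a'_k$, the expression
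\[
\sigma(s;u;y)=(\ad_{a_1',y_1}\cdots\ad_{a_k',y_k}P_u)(s_1,\dots,s_M),\qquad y_1,\dots,y_k\in\cO_X,
\]
does not vanish identically. We have $\ad_{a,yy'}=y\ad_{a,y'}+y'\ad_{a,y}+\ad_{a,y}\ad_{a,y'}$ and $I\cN=0$. So the maximality of $k$ shows that $\sigma$ is $\cO_X$-linear in each of the arguments $s$ and $u$, and is a derivation in each of the arguments $y$. By the maximality of $j$, it vanishes when one of the $y$ lies in $I$. Thus $\sigma$ is a nonzero morphism of coherent sheaves on $W$,
\[
\sigma:\cS\otimes\Omega_W^{\otimes k}\to\cN,\qquad\cS=\fb^{\otimes w/m}\otimes\ft^{\otimes w'}\otimes I^{\otimes j}.
\]
By \eqref{eq:small} and \eqref{eq:lowerorder},
\begin{equation}\label{eq:S}
\mu_{\min}(\cS)\ge-wK\cdot\gamma-\theta w .
\end{equation}

\smallskip
\emph{Step 3: passage to $V$.} Take a smooth projective modification $E'\to E$ with a morphism $g:E'\to V$, and put $\cN'=g_*\cO_{E'}(-pE)$. Then $\cN=\nu_*\cN'$, and $\sigma$ induces a meromorphic map from $\nu^*\cS\otimes\Omega_V^{\otimes k}$ to $\cN'$. We bound its poles over the locus where $\nu$ is finite.

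Let $f$ be a local section of the conductor $\mathfrak c$ of $W$. By the maximality of $j$, the operator $P_u$ depends on $s_a$ only modulo $I\cS_a$. Hence
\[
(g_1,\dots,g_M)\longmapsto P_u(fg_1s_1,\dots,fg_Ms_M)\in\cN
\]
is defined for $g_a\in\nu_*\cO_V$. Apply $\ad_{a'_1,y_1}\cdots\ad_{a'_k,y_k}$ with $y_1,\dots,y_k\in\nu_*\cO_V$, and evaluate at $g_a=1$. The result is a section of $\cN$ which equals $f^M\sigma(s;u;y)$ on the smooth locus of $W$. So, apart from $\nu$-exceptional divisors, the poles of $\sigma$ are bounded by $M\Gamma$, where $\Gamma$ is the divisorial part of $\mathfrak c\cO_V$. By Lemma~\ref{lem:direct}(2) and \eqref{eq:small},
\begin{equation}\label{eq:N}
\mu_{\max}(\cN'(M\Gamma))\le\theta w .
\end{equation}

\smallskip
\emph{Step 4: comparison of slopes.} Filter $T_V$ by the Harder--Narasimhan filtration of $\cE$, followed by $T_V$ itself. Let $\mu_1,\dots,\mu_\rho$ be the slopes of $\cE$, where $\rho=\rank\cE$, and put $\mu_b=\mu_{\max}(T_V/\cE)$ for $\rho<b\le d$. The dual filtration of $\Omega_V$ induces a lexicographic filtration of $\Omega_V^{\otimes k}$. At the first step on which $\sigma$ is nonzero, it induces a nonzero map on $\nu^*\cS\otimes\mathcal Q$. Here $\mathcal Q$ is a tensor product of $k$ graded pieces of $\Omega_V$.

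At a general point of $W\cap U$, choose functions $y_1,\dots,y_d$ whose differentials form a basis adapted to the filtration at that point, with $y_b\in\cY$ for $b>\rho$. Then $\sigma$ is nonzero on a tensor product of the $dy_b$ which represents a basis vector of $\mathcal Q$. If $dy_b$ occurs $k_b$ times in it, then $\mu_{\min}(\mathcal Q)=-\sum k_b\mu_b$. By Lemma~\ref{lem:order}(1) and \eqref{eq:lowerorder},
\[
k_b\le w+nw',\qquad\sum_bk_b\le r(w+nw'),\qquad\sum_{b>\rho}k_b\le\theta w .
\]
Hence $\sum k_b\mu_b\le w\varphi_\cE(r)+\theta w$. Since the map is nonzero, $\mu_{\min}(\cS)+\mu_{\min}(\mathcal Q)\le\mu_{\max}(\cN'(M\Gamma))$. With \eqref{eq:S} and \eqref{eq:N}, this gives $-K\cdot\gamma\le\varphi_\cE(r)+\theta$. Now let $\varepsilon\to0$ and then $\eta\to0$.
\end{proof}

Finally we turn slopes into rational curves. The positivity argument below follows \cite{CH20} and \cite[Section 3]{CP25}.

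\begin{proposition}\label{prop:bb}
Let $\cE\subset T_V$ be a foliation with $\varphi_\cE(x)>0$, let $H$ be a nef class on $V$, and let $\ell>(x+1)H\cdot\gamma/\varphi_\cE(x)$. Then the rational curves $C$ tangent to $\cE$ with $H\cdot C\le\ell$ have Zariski dense union.
\end{proposition}

\begin{proof}
Choose a Harder--Narasimhan piece $\cV\subset\cE$, of rank $s$, which maximizes $\deg\cV/(s+1)$. Then $\mu_{\min}(\cV)>0$. The piecewise linear function $\varphi_\cE(x)$ is at most $(x+1)\deg\cV/(s+1)$ at its break points, hence everywhere. So $a=\ell/(s+1)$ satisfies $(K_\cV+H/a)\cdot\gamma<0$. The bracket $\wedge^2\cV\to\cE/\cV$ vanishes because $2\mu_{\min}(\cV)>\mu_{\max}(\cE/\cV)$, so $\cV$ is a foliation.

A foliation of positive minimal slope on a compact K\"ahler manifold is induced by a meromorphic map with rationally connected general fibres, by \cite[Theorem 1.4]{Ou25} and \cite[Corollary 1.5]{CP25}. After blowing up $V$, this map is a fibration $g:V\to T$. Its smooth fibres $Z$ are simply connected and have $H^{2,0}(Z)=0$. Thus $H^{1,1}(V,\R)$ and $H^2(V,\R)$ have the same image in $H^2(Z,\R)$, which is a rational subspace. So there is a K\"ahler form $\xi$ such that $\xi-H/a$ is a K\"ahler class, $(K_\cV+\xi)\cdot\gamma<0$, and the class of $\xi|_Z$ is rational.

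Suppose that for some divisible $m$ the class $m(K_Z+\xi)$ is effective on every smooth fibre. Over a ball of regular values of $g$, the form $m\xi$ is the curvature of a Hermitian holomorphic line bundle $L$, unique up to isometry. Hence the fibrewise volume form
\[
\sup\Big\{|u|^{2/m}: u\in H^0(Z,mK_Z+L),\ \textstyle\int_Z|u|^{2/m}\le1\Big\}
\]
is globally defined. By \cite{BP08} and \cite[Section 4.2]{PT18}, it defines a singular metric on $K_\cV$ with curvature $\ge-\xi$, over the regular values outside a proper analytic subset. Near a regular point of $\cV$, the fibres contain polydiscs of a fixed size in the leaf coordinates. So the mean value inequality bounds the weight of this metric from above there. The metric therefore extends to $V\setminus\Sing\cV$, and then to $V$. This makes $K_\cV+\xi$ pseudo-effective, a contradiction.

By semicontinuity, $K_Z+\xi$ is not big for very general $Z$, so $K_Z+H/a$ is not pseudo-effective. By \cite{BDPP13}, the projective manifold $Z$ is covered by curves $\Gamma$ with $H\cdot\Gamma<-aK_Z\cdot\Gamma$. By \cite[Theorem 1.1]{JLR25}, each point of such a curve lies on a rational curve $C\subset Z$ with
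\[
H\cdot C\le(s+1)\frac{H\cdot\Gamma}{-K_Z\cdot\Gamma}\le\ell .\qedhere
\]
\end{proof}

\section{Proof of the main theorems}

We use the notation of Theorem~\ref{thm:cone}, with $\cG=T_X$ if no $\cG$ is given. We first describe the null locus of a nef adjoint class.

\begin{proposition}\label{prop:null}
Let $\omega$ be a K\"ahler class such that $\alpha=K+\omega$ is nef. Let $W$ be a component of $\Null\alpha$ which lies in no non-lc center. Then $W$ is the Zariski closure of a union of rational curves $C$ with
\[
\alpha\cdot C=0,\qquad0<-K\cdot C\le\min\{r,\dim W\}+1 .
\]
If $W\not\subset\Sing\cG$, they can be taken tangent to $\cG$. If $\cG$ has rank one, then $W\not\subset\Sing\cG$.
\end{proposition}

\begin{proof}
If $W=X$, put $K'=K$. Otherwise write $\pi^*(\alpha-\kappa\omega)=N+D$ as in Theorem~\ref{thm:null}, and set
\[
\lambda=\inf\{A(E)/\ord_E(D): E\text{ has center }W,\ \ord_E(D)>0\}\in[0,\infty).
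\]
Adding $\lambda D$ to the boundary and $\lambda N$ to the nef part gives a gfq with class $K'=K+\lambda(\alpha-\kappa\omega)$ and log discrepancies $A(E)-\lambda\ord_E(D)$. Recall that $W$ is a component of $\pi(\Supp D)$. So $\ord_E(D)=0$ when the center of $E$ strictly contains $W$, and $\ord_E(D)/\ord_E(I)$ is bounded when the center is $W$. Hence $W$ is a limit lc center of the new gfq.

Put $d=\dim W$ and $x=\min\{r,d\}$. Only finitely many classes of curves have $\omega\cdot C\le x+2$. So there are $a>0$ and $\ell\in(x+1,x+2)$ such that, for $H=\omega+a\alpha$, the inequality $H\cdot C\le\ell$ forces $\alpha\cdot C=0$ and $-K\cdot C=\omega\cdot C\le x+1$.

Take $\chi=\alpha+s\omega$ with $s>0$, and $\gamma=\nu^*\chi^{d-1}$. Let $k$ be maximal with $\alpha^k\cdot\omega^{d-k}\cdot W>0$; then $k<d$. As $s\to0$, the number $\omega\cdot\gamma$ has exact order $s^{d-1-k}$, while $\alpha\cdot\gamma=O(s^{d-k})$. So for small $s$ we have $-K'\cdot\gamma>0$ and $(x+1)H\cdot\gamma<-\ell K'\cdot\gamma$. By Proposition~\ref{prop:subadj},
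\[
\varphi_{\cE_W}(x)=\varphi_{\cE_W}(r)\ge-K'\cdot\gamma>0 .
\]
In particular $\cE_W\ne0$, which proves the last assertion. Now apply Proposition~\ref{prop:bb}. Keep the curves which meet the locus where $\nu$ is an isomorphism and, if $W\not\subset\Sing\cG$, do not map into $\Sing\cG$. Their images in $W$ are the required curves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Among the rational curves which satisfy $0<-K\cdot C\le r+1$ and the condition in (3), choose one curve $C_j$ in each class. If $(K+\omega)\cdot C_j<0$, then $\omega\cdot C_j<r+1$. This proves (2), and shows that $\Lambda$ is at most countable.

Let $\mathcal C$ be the right side of (1). By (2), the rays $\R_{\ge0}[C_j]$ accumulate only in $\NA(X)_{K\ge0}$. So $\mathcal C$ is the cone over the convex hull of a compact subset of a slice of $\NA(X)$, and it is closed. Suppose that $\mathcal C\ne\NA(X)$. Then there is a nef class $\alpha$ which is positive on $\mathcal C\setminus\{0\}$ but is not K\"ahler. The class $-K$ is positive on the nonzero elements of $\NA(X)\cap\alpha^\perp$. After multiplying $\alpha$ by a large number, $\omega=\alpha-K$ is therefore K\"ahler.

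By Theorem~\ref{thm:null}, the set $\Null\alpha$ has a component $W$. If $W$ lies in no non-lc center, then Proposition~\ref{prop:null} gives $\alpha\cdot C_j=0$ for some $j$, which is impossible. Otherwise, with $d$ and $k$ as in the previous proof, $\alpha^k\cdot\omega^{d-1-k}\cdot W$ is a nonzero element of $\NA(X)_{-\infty}$ on which $\alpha$ vanishes. This is also impossible, so (1) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Here $\NA(X)_{-\infty}=0$. The class $K+\omega$ is positive on $\NA(X)_{K\ge0}\setminus\{0\}$ and on each $C_j$. By Theorem~\ref{thm:cone} it is positive on $\NA(X)\setminus\{0\}$, hence K\"ahler. If there are no rational curves, this applies to every K\"ahler class $\omega$, so $K$ is nef.
\end{proof}

\begin{remark}\label{rmk:final}
Let $X$ be projective. Restricting functionals to the classes of $\R$-Cartier divisors maps $\NA(X)$ onto $\NE(X)$. Indeed, the image is closed, contains all curves, and is nonnegative on ample divisors. The same holds for the normalizations of the non-lc centers. Hence Theorem~\ref{thm:cone} remains true with $\NE$ in place of $\NA$.

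For the sharpness of the bound, let $T$ be any complex torus and let $\cF$ be the foliation by the fibres of $\mathbb P^r\times T\to T$. It is log canonical, $K_\cF$ is not nef, and every rational curve $C$ has $-K_\cF\cdot C\ge r+1$. We do not claim that the bound is sharp when the $\cF_i$ have different ranks.
\end{remark}

\end{document}
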